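\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\divergence}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
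\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\ini}{\mathrm{in}}
\allowdisplaybreaks

\begin{document}
\title[2D MHD system with space-time white noise on the plane]{The two-dimensional magnetohydrodynamics system forced by space-time white noise on the whole plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the magnetohydrodynamics system on $\R^2$ forced by space-time white noise of the same intensity everywhere, for which global solutions were known only on the torus. For arbitrary positive viscosity and magnetic diffusivity and non-decaying data, we construct a global solution, prove that it is Markov and unique in law, and identify it as the infinite-volume limit of the periodic systems. We use no invariant measure, vorticity bound, or damping. Existence rests on a local energy estimate that is independent of the volume, and uniqueness on a filtering argument which shows that the pressure brings in no information from infinity.
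\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation from physics and mathematics}
The statistical theory of turbulence concerns a fluid that fills the whole space and is stirred in the same way everywhere. This is the setting of the renormalization group analysis of Forster, Nelson, and Stephen \cite{FNS77} for the Navier-Stokes equations, and of Fournier, Sulem, and Pouquet \cite{FSP82} for the magnetohydrodynamics (MHD) system. Their force is Gaussian, white in time, and homogeneous and isotropic in space, the basic example being space-time white noise (STWN). Their predictions concern wave numbers tending to zero, which a torus of fixed size does not have. They thus presuppose that the equations determine a stochastic process in infinite volume, regardless of how the infrared and ultraviolet cutoffs are removed.

For the two-dimensional (2D) MHD system forced by STWN, Yamazaki \cite{Y23} dealt with the ultraviolet problem by proving global well-posedness on the torus. The purpose of this manuscript is to remove the infrared cutoff as well.

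\subsection{Main equations}
We write $\langle x\rangle\triangleq(1+|x|^2)^{1/2}$, $B(x,R)$ for an open ball, $\Pi$ for the Leray projection, and $(\divergence G)_i\triangleq\sum_j\partial_jG_{ij}$. The divergence-free velocity and magnetic fields $u$ and $b$ on $\R^2$ solve
\begin{subequations}\label{MHD}
\begin{align}
&\partial_tu+\Pi\divergence(u\otimes u-b\otimes b)=\nu_u\Delta u+\sigma_u(|\nabla|)\Pi\xi_u,\\
&\partial_tb+\Pi\divergence(b\otimes u-u\otimes b)=\nu_b\Delta b+\sigma_b(|\nabla|)\Pi\xi_b.
\end{align}
\end{subequations}
Here $\nu_u,\nu_b>0$, $\xi_u$ and $\xi_b$ are independent $\R^2$-valued STWN, and $\sigma_u,\sigma_b$ are continuous functions on $[0,\infty)$ such that
\begin{equation}\label{sigma}
0<c\le\sigma_u(s),\sigma_b(s)\le C\langle s\rangle^{\alpha}\qquad\text{for some }\alpha\in[0,\tfrac18).
\end{equation}
The main case is STWN itself, $\sigma_u=\sigma_b=1$.

We use the Els\"asser variables $U=(U^+,U^-)\triangleq(u+b,u-b)$. For two such pairs $a,a'$, let $Q(a,a')^\pm$ be the trace-free part of $a^\pm\otimes a'^{\mp}$, and let $(a'\cdot\nabla a)^\pm\triangleq(a'^{\mp}\cdot\nabla)a^\pm$. As $\Pi\divergence$ annihilates scalar matrices, \eqref{MHD} becomes
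\begin{equation}\label{Els}
dU=\big(\Lambda\Delta U-\Pi\divergence Q(U,U)\big)dt+dW,\qquad(\Lambda U)^\pm\triangleq\nu_+U^\pm+\nu_-U^\mp,
\end{equation}
where $\nu_\pm\triangleq\frac12(\nu_u\pm\nu_b)$. The smallest eigenvalue of $\Lambda$ is $\nu\triangleq\nu_+-|\nu_-|>0$. The Wiener process $W$ satisfies $\E\langle W(t),\varphi\rangle^2=t\|\varphi\|_\sigma^2$ for test functions $\varphi=(\varphi^+,\varphi^-)$, where
\begin{equation}\label{cov}
\|\varphi\|_\sigma^2\triangleq\|\sigma_u(|\nabla|)\Pi(\varphi^++\varphi^-)\|_{L^2}^2+\|\sigma_b(|\nabla|)\Pi(\varphi^+-\varphi^-)\|_{L^2}^2\ge2c^2\|\Pi\varphi\|_{L^2}^2.
\end{equation}

To define the pressure for non-decaying fields, we fix a radial $\phi\in C_c^\infty(B(0,\frac12))$ with integral one and write
\begin{equation}\label{split}
\Pi\divergence G=\cK G+\Gamma*(\phi*G),\qquad\cK\triangleq(1-\phi*\phi*{})\Pi\divergence,
\end{equation}
where $\Gamma$ is the kernel of $\phi*\Pi\divergence$. It is smooth and $|\Gamma(x)|\le C\langle x\rangle^{-3}$. The operator $\cK$ has order one and a Lipschitz symbol. Its kernel is supported in $B(0,1)$, by the mean value property of $\log|x|$. We take \eqref{split} as the definition of $\Pi\divergence G$ whenever $\int\langle x\rangle^{-3}|\phi*G|dx<\infty$.

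\subsection{Previous works}
On the torus, Da Prato and Debussche \cite{DD02} solved the 2D Navier-Stokes equations with STWN globally by means of a Gaussian invariant measure. Hairer and Rosati \cite{HR24} found a proof that does not need this measure. Yamazaki \cite{Y23} extended it to the MHD system with $\nu_u=\nu_b$, for which no explicit invariant measure is known. Hairer and Zhao \cite{HZ24} obtained bounds uniform in time for the Navier-Stokes equations with noise that is weak at high frequencies. The last three works choose a frequency cutoff according to the total energy of a remainder, which is infinite on the plane.

Global results for singular stochastic PDEs on the whole space rely on linearity \cite{HL15}, strong damping \cite{MW17,GH19}, a maximum principle \cite{ZZZ22,SZZ26}, or a Gaussian invariant measure \cite{GT20}; see \cite{SZZ26} for a recent overview. None of these is available for \eqref{MHD}. The existence of homogeneous statistical solutions of the Navier-Stokes equations goes back to Vishik and Fursikov \cite{VF88}. The well-posedness theory for bounded data on $\R^2$ in \cite{GMS01,Z13,G17} uses the maximum principle for the vorticity, which the Lorentz force destroys.

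\begin{remark}\label{obstacles}
Besides the roughness of the noise, there are two obstacles, which we describe informally. First, the energy flux into a ball of radius $R$ is of order $R^{-1}\int|U|^3$. Ladyzhenskaya's inequality then gives only $y'\le Cy^2$ for the energy per unit area $y$, however large $R$ is. Second, the difference of two solutions may grow by a factor $\exp(C\iint|\nabla U|^2)$. Even for a smooth Gaussian field, this factor reaches $\ell^{C(T)}$ on some unit ball within distance $\ell$ of the origin. The influence through the pressure decays only like a fixed power of $\ell$. Hence a Gronwall argument cannot exclude that a discrepancy enters from infinity.
\end{remark}

\section{Statement of main results and new ideas}
Let $\cC^s\triangleq B^s_{\infty,\infty}(\R^2)$, $\phi_i\triangleq4^i\phi(2^i\cdot)$, and $L^q_TE\triangleq L^q(0,T;E)$. Sobolev spaces on balls carry the restriction norms.

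\begin{define}\label{def}
Let $W$ be an $(\cF_t)$-Wiener process with covariance \eqref{cov} on some filtered probability space. An adapted divergence-free process $U$ with paths in $C([0,\infty);H^{-1}_\loc)$ is a \emph{tempered solution} if the following hold.
\begin{enumerate}
\item Almost surely (a.s.), $Q(\phi_i*U,\phi_i*U)$ converges as $i\to\infty$ to a distribution $Q(U)$ on $(0,\infty)\times\R^2$.
\item There are measurable processes $v,z$ with $U=v+z$ such that, for each $T>0$, some constant $A$ satisfies $\|z\|_{L^\infty_T\cC^{-1/8}}\le A$ a.s. and
\begin{equation}\label{tail}
\PP\big(\cN_T(x,R)>AR^2\big)\le Ae^{-R^2}\qquad\forall\,x\in\R^2,\ R\ge1.
\end{equation}
Here, with $B=B(x,R)$,
\[
\cN_T(x,R)\triangleq\|v\|^2_{L^\infty_TL^2(B)}+\|\nabla v\|^2_{L^2_TL^2(B)}+\|\phi*Q(U)\|_{L^\infty_TL^1(B)}+\|Q(U)\|_{L^2_TH^{-1/2}(B)}.
\]
\item A.s., $U(t)=U(0)+\int_0^t(\Lambda\Delta U-\Pi\divergence Q(U))ds+W(t)$ as distributions for all $t\ge0$.
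\end{enumerate}
\end{define}

Condition \eqref{tail} says that the energy is extensive, with the large deviations that a homogeneous Gaussian field has. It is an analogue of Ruelle's superstability estimates \cite{R70}.

Let $U^\ini$ be divergence-free and belong to $H^1_\uloc$, i.e., $\sup_x\|U^\ini\|_{H^1(B(x,1))}<\infty$. For $L\in\N$, let $U^\ini_L$ be any $L\Z^2$-periodic divergence-free fields that are bounded in $H^1_\uloc$ and converge to $U^\ini$ in $L^2_\loc$. Such fields are obtained by cutting off the stream functions, which grow at most linearly, at scale $L$. Let $U^{L,n}$ solve \eqref{Els} on $\mathbb T_L\triangleq(\R/L\Z)^2$ with data $U^\ini_L$, where $\xi_u,\xi_b$ are periodic STWN restricted to frequencies of modulus in $(0,n]$. This noise is finite-dimensional. Hence the classical 2D theory (e.g. \cite{ST83}) gives a unique global solution with paths in $C([0,T];H^1)\cap L^2_TH^2$. We regard it as a periodic field on $\R^2$.

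\begin{theorem}\label{thmE}
Assume \eqref{sigma}, and let $U^\ini\in H^1_\uloc$ be divergence-free. Along every sequence with $L,n\to\infty$, the laws of $U^{L,n}$ are tight in $C([0,\infty);H^{-1}_\loc)$. Every limit point is the law of a tempered solution on $[0,\infty)\times\R^2$ with $U(0)=U^\ini$.
\end{theorem}

\begin{theorem}\label{thmU}
Assume \eqref{sigma}. For a tempered solution, the law of $(U,W)$ is determined by the law of $U(0)$. Moreover, every tempered solution is a Markov process.
\end{theorem}

Definition \ref{def} is invariant under rigid motions, so the two theorems give the following.

\begin{corollary}\label{cor}
As $L,n\to\infty$ at arbitrary relative rates, $U^{L,n}$ converges in law to a Markov process whose law does not depend on the choice of $U^\ini_L$. If $U^\ini$ is constant, e.g. a fluid at rest in a uniform magnetic field, this law is invariant under translations. If $U^\ini=0$, it is also invariant under rotations.
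\end{corollary}

\begin{remark}
One may in particular let $n\to\infty$ first whenever that limit exists, as in the setting of \cite{Y23}. Thus Corollary \ref{cor} identifies the infinite-volume limit of the solutions constructed there. We stress that uniqueness is proven in law, within the class of Definition \ref{def}. We do not prove path-wise uniqueness, and in view of Remark \ref{obstacles} we do not know whether to expect it.
\end{remark}

\begin{remark}
Let us describe the new ideas and their origins.
\begin{enumerate}
\item We replace the energy by $\sum_j\int F_j(\Delta_jU^\pm)$, where $\Delta_j$ are Littlewood-Paley blocks and the convex function $F_j$ is quadratic above a threshold and very flat below it. Transport by low frequencies leaves this functional unchanged. Consequently, the energy injected per unit area is of order one, with no logarithmic loss, and no paracontrolled ansatz is needed. Splitting the solution into a large $L^2$ part and a small rough part, and treating part of the noise by It\^o's formula, are ideas from \cite{HZ24}. Thin Littlewood-Paley annuli allow $\nu_u\ne\nu_b$.
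\item We overcome the first obstacle in Remark \ref{obstacles} by choosing the averaging radius according to the history of the solution. This adapts the argument of Fritz and Dobrushin \cite{FD77} for infinite particle systems in the plane.
\item For the second obstacle, we regard the long-range part of the pressure as part of the force. The remaining equation has finite range. With an exponential weight that depends on the local dissipation, we show that its solution is an almost local function of the modified force (Proposition \ref{local}).
\item We then measure what an observer of the modified force in $B(0,r)$ learns about the past. Nonlinear filtering bounds this by what he would gain from a larger ball. The resulting inequality forces the information to vanish, exactly because $\int^\infty\frac{dr}{r\log r}=\infty$ (Proposition \ref{info}). Bounding the information in a region by its increments is the idea behind the 2D argument of Holley and Stroock \cite{HS77} and the entropy hierarchy of Lacker \cite{L23}. This step uses the lower bound in \eqref{sigma}, and no Lipschitz estimate for the full system.
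\end{enumerate}
\end{remark}

Section \ref{prelim} contains preliminaries. We prove Theorem \ref{thmE} in Section \ref{secE} and Theorem \ref{thmU} in Section \ref{secU}; the two sections are independent. Some computations are left to the Appendix.

\section{Preliminaries}\label{prelim}
\subsection{Notations and assumptions}
We fix $T>0$. The constants in $\lesssim$ may depend on $T$, the coefficients of \eqref{MHD}, and the bound on the data in $H^1_\uloc$, but never on $L$, $n$, or a ball. We fix $\alpha'\in(\alpha,\frac18)$ and $p$ such that $p(\frac18-\alpha')\ge4$. Parameters $\lambda$, $R_0$, and $\epsilon$ will be fixed below, in this order.

For $x_0\in\R^2$ and $R\ge1$ we set
\[
\rho(x)=\rho_{x_0,R}(x)\triangleq\Big\langle\frac{x-x_0}R\Big\rangle^{-3},\qquad\|g\|_q\triangleq\|g\|_{L^q(\R^2,\rho\,dx)},\qquad\langle g,g'\rangle_\rho\triangleq\int_{\R^2}\rho\,g\cdot g'dx.
\]
Then $\int\rho\lesssim R^2$, $|\nabla^i\rho|\lesssim R^{-i}\rho$, and $\rho(x+y)\le(1+|y|/R)^3\rho(x)$.

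We will use the following consequences of Bony's estimates \cite[Theorems 2.82 and 2.85]{BCD11}:
\begin{subequations}\label{prod}
\begin{align}
\|fg\|_{H^{s+s'-1}}&\lesssim\|f\|_{H^s}\|g\|_{H^{s'}}&&\text{if }s,s'<1\text{ and }s+s'>0,\\
\|fg\|_{H^{-s'}}&\lesssim\|f\|_{\cC^{-1/8}}\|g\|_{H^s}&&\text{if }s,s'>\tfrac18.
\end{align}
\end{subequations}

\subsection{Littlewood-Paley decomposition with thin annuli}
Let $\lambda\in(1,\frac54]$ and $N_j\triangleq\lambda^j$. Choose smooth radial functions with $\sum_{j\ge0}\psi_j^2=1$, where $\supp\psi_0\subset\{|\xi|\le\lambda\}$, $\psi_j=\psi(\cdot/N_j)$ for $j\ge1$, and $\supp\psi\subset\{\lambda^{-1}\le|\xi|\le\lambda\}$. Let $\Delta_j$ be the Fourier multiplier with symbol $\psi_j$, and $T_j\triangleq\Delta_j\Pi\divergence$. A \emph{$j$-block} is a periodic function with spectrum in $\supp\psi_j$. We write $k\sim l$ if $\frac18\le N_k/N_l\le8$. The next two lemmas are proven in the Appendix.

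\begin{lemma}\label{thin}
There is a Schwartz function $\kappa$ with $\|\kappa\|_{L^1}\le C(\lambda-1)^{1/2}$, where $C$ is absolute, such that $-\Delta g=N_j^2(g+\kappa_j*g)$ for every $j$-block $g$ with $j\ge1$. Here $\kappa_j\triangleq N_j^2\kappa(N_j\cdot)$.
\end{lemma}

We fix $\lambda$ and then $R_0\ge1$ so that
\begin{equation}\label{lambda}
24p\nu_+\|\kappa\|_{L^1}\le\nu,\qquad\int|\kappa(y)|(1+|y|/R_0)^3dy\le2\|\kappa\|_{L^1}.
\end{equation}

\begin{lemma}\label{LP}
The following hold uniformly in $x_0$, $R\ge1$, and the indices. Here $g_j$ is a $j$-block and $q\in[1,\infty]$.
\begin{enumerate}
\item The operators $\Delta_j$, and $\Pi\Delta_j$ for $j\ge1$, are bounded for $\|\cdot\|_q$. Moreover $\|T_jG\|_q\lesssim N_j\|\Delta_jG\|_q$ and $\|\nabla g_j\|_q\lesssim N_j\|g_j\|_q$. If $j\ge1$, then $\|e^{t\Delta}g_j\|_q\lesssim e^{-ctN_j^2}\|g_j\|_q$.
\item $\|\sum_jg_j\|_2^2\lesssim\sum_j\|g_j\|_2^2$.
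\item $|\int g\cdot(\rho T_jG-T_j(\rho G))dx|\lesssim R^{-1}\|g\|_3\|G\|_{3/2}$.
\item For a divergence-free $k$-block $a_k$ and a divergence-free $l$-block $a'_l$, define
\[
\cR_j(a_k,a'_l)\triangleq T_jQ(a_k,a'_l)-1_{\{l\le j\}}\,a'_l\cdot\nabla\Delta_ja_k.
\]
Both this and $\Delta_jQ(a_k,a_l')$ vanish unless the two largest of $j,k,l$ are related by $\sim$. If $\frac1q=\frac1{q_1}+\frac1{q_2}$, then
\[
\|\cR_j(a_k,a'_l)\|_q\lesssim\min(N_j,N_k,N_l)\|a_k\|_{q_1}\|a'_l\|_{q_2}.
\]
\end{enumerate}
\end{lemma}

\subsection{Thresholds}
Define $h$ by $h(0)=h'(0)=0$ and $h''(s)=\min(s^{p-2},1)$. For $\epsilon\in(0,1)$ and $y\in\R^2$, set
\[
\tau_j\triangleq\epsilon N_j^{1/8},\qquad F_0(y)\triangleq\tfrac12|y|^2,\qquad F_j(y)\triangleq\tau_j^2h(|y|/\tau_j)\ \ (j\ge1),\qquad G_j(y)\triangleq y-\nabla F_j(y).
\]

\begin{lemma}\label{F}
The maps $\nabla F_j$ and $G_j$ are $1$-Lipschitz and vanish at $0$, and
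\begin{equation}\label{F1}
|G_j|\le\tau_j,\qquad|\nabla F_j|^2\le2F_j,\qquad F_j(y)\le y\cdot\nabla F_j(y)=|y||\nabla F_j(y)|\le pF_j(y).
\end{equation}
For every $\gamma>0$ and $0\le a\le N_j^{\alpha'}$,
\begin{equation}\label{F2}
a|\nabla F_j|+a^2|\nabla^2F_j|\le\gamma F_j+C_{\gamma,\epsilon}N_j^{-3}.
\end{equation}
\end{lemma}
\begin{proof}
The case $j=0$ is clear. For $j\ge1$, the Hessian has eigenvalues $h''(s)$ and $h'(s)/s$, which lie in $[0,1]$. Next, \eqref{F1} follows from $0\le s-h'\le1$, $0\le h''\le1$, and $sh''\le(p-1)h'$. The latter also gives $|y||\nabla F_j|+|y|^2|\nabla^2F_j|\lesssim F_j$, and hence \eqref{F2} when $|y|\ge C_\gamma a$. When $|y|\le C_\gamma a$, the left side of \eqref{F2} is at most $C_\gamma'a^p\tau_j^{2-p}$, and we use the choice of $p$.
\end{proof}

\section{Proof of Theorem \ref{thmE}}\label{secE}
We write $U=U^{L,n}$ and $W$ for its noise, and let $X(t)\triangleq\int_0^te^{(t-s)\Lambda\Delta}dW(s)$. We apply $\nabla F_j$ and $G_j$ to the two Els\"asser components separately, and define
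\[
f_j\triangleq\nabla F_j(\Delta_jU),\qquad v_j\triangleq\Pi\Delta_jf_j,\qquad z_j\triangleq\Pi\Delta_jG_j(\Delta_jU),\qquad\bar z_j\triangleq\Pi\Delta_jG_j(\Delta_jX).
\]
Here $v_0=\Delta_0^2U$ and $z_0=\bar z_0=0$. Then $U_j\triangleq\Delta_j^2U=v_j+z_j$, so that $U=v+z$ with $v\triangleq\sum v_j$ and $z\triangleq\sum z_j$. Given a weight $\rho=\rho_{x_0,R}$ with $R_0\le R\le L$, the energy and the dissipation are
\[
\cE\triangleq\sum_j\int\rho\,e_j,\qquad\cD\triangleq\sum_jN_j^2\int\rho\,e_j,\qquad\text{where }e_j\triangleq\sum_\pm F_j(\Delta_jU^\pm).
\]
We set $\cE^*(t)\triangleq\sup_{s\le t}\cE(s)$. By Lemmas \ref{LP} and \ref{F}, with constants independent of $\epsilon$,
\begin{equation}\label{basic}
\|v_j\|_q\lesssim\|f_j\|_q,\quad\|z_j\|_\infty+\|\bar z_j\|_\infty\lesssim\tau_j,\quad\sum_j\|f_j\|_2^2\le2\cE,\quad\sum_jN_j^2\|f_j\|_2^2\le2\cD.
\end{equation}
In particular $\|v\|_2^2\lesssim\cE$, $\|\nabla v\|_2^2\lesssim\cD$, and $\|z\|_{\cC^{-1/8}}\lesssim1$.

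The linear solution will enter only through
\[
\cZ\triangleq\sup_{t\le T}\Big(\sup_kN_k^{1/2}\|\nabla F_k(\Delta_kX)\|_2+\sup_{j,\,k\sim l}N_j^{-1/2}N_k^{1/4}\|\Delta_jQ(\bar z_k,\bar z_l)\|_2\Big).
\]
Because $\bar z_k$ is bounded, $\cZ$ is a Lipschitz function of the noise. This leads to the following estimate, which is proven in the Appendix.

\begin{proposition}\label{noise}
For each $\epsilon$ there is $C$ such that $\PP(\cZ>CR)\le e^{-4R^2}$ for all $x_0$, $n$, and $1\le R\le L$.
\end{proposition}

Next, we compare $U$ with $X$. We do so in $L^1$, where the bound is linear in the energy. Define
\[
\cW(t)\triangleq\sup_{s\le t,\,j\ge1}N_j^{1/2}\|\Delta_j(U-X)(s)\|_1,\qquad\cS(t)\triangleq\sup_{s\le t,\,j\ge0}N_j^{-1/2}\|\Delta_jQ(U,U)(s)\|_1.
\]

\begin{proposition}\label{stress}
If $\epsilon$ is small enough, then on $[0,T]$
\begin{gather}
\cW+\cS\lesssim\cE^*+\cZ^2+R^2,\label{WS}\\
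\|\Delta_jQ(z_k,z_l)\|_2\lesssim N_k^{-1/16}\cW^{1/2}+N_j^{1/2}N_k^{-1/4}\cZ\qquad\text{for }k\sim l.\label{zz}
\end{gather}
\end{proposition}
\begin{proof}
The constants in this proof do not depend on $\epsilon$. As $G_k$ is $1$-Lipschitz and bounded by $\tau_k$,
\begin{equation}\label{zzbar}
\|z_k-\bar z_k\|_1\lesssim N_k^{-1/2}\cW,\qquad\|z_k-\bar z_k\|_2\lesssim N_k^{-3/16}\cW^{1/2}.
\end{equation}
The second bound and \eqref{basic} give \eqref{zz}. The first gives, for $k\sim l$,
\[
\|\Delta_jQ(z_k,z_l)\|_1\lesssim\epsilon N_k^{-3/8}\cW+RN_j^{1/2}N_k^{-1/4}\cZ.
\]
The pairs with $N_k,N_l\le8N_j$ contribute at most $CN_j^{1/4}R^2$ to $\|\Delta_jQ(z,z)\|_1$, and all other contributing pairs satisfy $k\sim l$. Hence $\|\Delta_jQ(z,z)\|_1\lesssim N_j^{1/2}(R^2+R\cZ+\epsilon\cW)$.

As $\nabla F_k$ is $1$-Lipschitz, $\|f_k\|_1\lesssim N_k^{-1/2}(\cW+R\cZ)$ for $k\ge1$, while $\|f_0\|_1\lesssim R\cE^{1/2}$. Only pairs with $N_l\le8N_jN_k$ contribute to $\Delta_jQ(v_k,z_l)$. Therefore
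\[
\|\Delta_jQ(v,z)\|_1+\|\Delta_jQ(z,v)\|_1\lesssim\epsilon N_j^{1/8}\sum_kN_k^{1/8}\|f_k\|_1\lesssim\epsilon N_j^{1/8}(\cW+R\cZ+R\cE^{1/2}).
\]
Finally $\|\Delta_jQ(v,v)\|_1\lesssim\cE$. We conclude that $\cS\lesssim\cE^*+\cZ^2+R^2+\epsilon\cW$.

On the other hand, Duhamel's formula for $U-X$ and Lemma \ref{LP} (1) give, for $j\ge1$,
\[
\|\Delta_j(U-X)(t)\|_1\lesssim\|\Delta_jU^\ini_L\|_1+N_j^{-1}\sup_{s\le t}\|\Delta_jQ(U,U)\|_1\lesssim N_j^{-1}R^2+N_j^{-1/2}\cS(t).
\]
Thus $\cW\lesssim R^2+\cS$. Since $U\in C([0,T];H^1)$, $\cW$ is finite, and we can absorb $\epsilon\cW$.
\end{proof}

To measure the speed at which energy travels, we take a parameter $M\ge1$ and define
\[
m(x)\triangleq(M+\log\langle x\rangle)^{1/2},\qquad V(t)\triangleq\sup_{j,x}\frac{|\Delta_jU(t,x)|}{N_jm(x)}.
\]
As $m(x+y)^2\le m(x)^2+\log(1+|y|)$, we have $|f_j|+|U_j|\lesssim N_jVm$ pointwise, uniformly in $M$.

\begin{proposition}\label{energy}
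Fix $\epsilon$ small enough. For $R_0\le R\le L$ there is a random variable $\cM^*\ge0$ with $\PP(\cM^*>2R^2)\le e^{-4R^2}$ such that, for all $t\le T$ and uniformly in $M$,
\begin{equation}\label{LEI}
\cE^*(t)+\int_0^t\cD\,ds\lesssim R^2+\cZ^2+\cM^*+\int_0^t\Big(\cE^*+\frac{V^4}{R^4}\sum_j\int\rho\,m^4e_j\Big)ds.
\end{equation}
\end{proposition}
\begin{proof}
We apply It\^o's formula to $F_j(\Delta_jU^\pm(t,x))$, integrate against $\rho$, and sum. All series converge by the regularity of $U$. We obtain
\[
d\cE=\Big(\sum_j\langle f_j,\Lambda\Delta\Delta_jU\rangle_\rho-\sum_j\langle f_j,T_jQ(U,U)\rangle_\rho+I_0\Big)dt+d\cM,
\]
where $I_0$ is the It\^o correction and $\cM$ is a continuous local martingale. Also $\cE(0)\lesssim R^2$. Below, $\gamma>0$ is arbitrarily small and $C$ may depend on $\gamma$ and $\epsilon$.

\emph{Diffusion.} Since $|\nabla F_j(y)|$ increases with $|y|$,
\begin{equation}\label{rearr}
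|\nabla F_j(y)||y'|+|\nabla F_j(y')||y|\le y\cdot\nabla F_j(y)+y'\cdot\nabla F_j(y')\le p(F_j(y)+F_j(y')).
\end{equation}
The first inequality and \eqref{F1} give $f_j\cdot\Lambda\Delta_jU\ge\nu e_j$. By \eqref{rearr} and \eqref{lambda}, each of the four terms of $\langle f_j,\Lambda\kappa_j*\Delta_jU\rangle_\rho$ is at most $3p\nu_+\|\kappa\|_{L^1}\int\rho e_j\le\frac\nu8\int\rho e_j$ in modulus. The block $j=0$ contributes at most $C\cE$. Hence Lemma \ref{thin} yields
\[
\sum_j\langle f_j,\Lambda\Delta\Delta_jU\rangle_\rho\le-\frac\nu2\cD+C\cE.
\]

\emph{Noise.} The variance of $\Delta_jW(1,x)$ is $O(N_j^{2+2\alpha})$. Thus \eqref{F2} with $a=N_j^\alpha$ gives $I_0\le\gamma\cD+CR^2$. As $R\le L$, the periodization of $\rho$ is uniformly bounded. Hence, by Plancherel's theorem on $\mathbb T_L$,
\[
\frac{d}{dt}\langle\cM\rangle\le C\sum_jN_j^{2\alpha}\|f_j\|_2^2\le\gamma\cD+C\cE.
\]
We set $\cM^*\triangleq\sup_t(\cM-\langle\cM\rangle)$. Its tail bound holds because $e^{2\cM-2\langle\cM\rangle}$ is a positive local martingale.

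\emph{Nonlinear term.} We write $\sum_j\langle f_j,T_jQ(U,U)\rangle_\rho=I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&\triangleq\sum_{l\le j}\langle f_j,U_l\cdot\nabla\Delta_jU\rangle_\rho,\qquad\quad I_2\triangleq\sum_{j,k,l}\langle\Delta_jv,\cR_j(v_k,v_l)\rangle_\rho,\\
I_3&\triangleq\sum_{j,k,l}\Big(\langle f_j-\Delta_jv,\cR_j(v_k,v_l)\rangle_\rho+\langle f_j,\cR_j(v_k,z_l)+\cR_j(z_k,v_l)\rangle_\rho\Big),\\
I_4&\triangleq\sum_{j,k,l}\langle f_j,\cR_j(z_k,z_l)\rangle_\rho.
\end{align*}

The first two terms are fluxes. By the chain rule and $\nabla\cdot U_l^\mp=0$,
\[
|I_1|=\Big|\sum_\pm\sum_{l\le j}\int(U_l^\mp\cdot\nabla\rho)F_j(\Delta_jU^\pm)\Big|\lesssim\frac VR\sum_jN_j\int\rho\,m\,e_j.
\]
Next, $I_2=\sum_j\langle\Delta_jv,T_jQ(v,v)\rangle_\rho+\frac12\sum_\pm\sum_{l\le j}\int(v_l^\mp\cdot\nabla\rho)|\Delta_jv^\pm|^2$. In the first sum we move $\rho$ inside $T_j$ by Lemma \ref{LP} (3). Since $v$ is divergence-free and $\sum\Delta_j^2=1$,
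\[
\sum_j\int\Delta_jv\cdot T_j(\rho Q(v,v))=-\sum_\pm\int\rho\,(v^\mp\cdot\nabla)v^\pm\cdot v^\pm=\frac12\sum_\pm\int(v^\mp\cdot\nabla\rho)|v^\pm|^2.
\]
Therefore $|I_2|\lesssim R^{-1}(\sum_j\|f_j\|_3)^3\lesssim R^{-1}\sum_jN_j^{1/2}\|f_j\|_3^3$. As $|f_j|^3\lesssim N_jVm\,e_j$, Young's inequality gives
\[
|I_1|+|I_2|\le C\sum_j\int\rho\,N_j^{3/2}\frac{Vm}Re_j\le\gamma\cD+C\frac{V^4}{R^4}\sum_j\int\rho\,m^4e_j.
\]

For $I_3$, note that $f_j-\Delta_jv=\Delta_jz-G_j(\Delta_jU)$ is bounded by $C\tau_j$. Let $N_{\min}$ and $N_{\max}$ be the smallest and largest of $N_j,N_k,N_l$. Each term has one factor bounded in $L^\infty$ by a constant times $\epsilon N_{\max}^{1/8}$. The other two factors, with indices $i$ and $i'$ say, are bounded in $\|\cdot\|_2$ by constants times $N_i^{-1}\cD^{1/2}$ and $N_{i'}^{-1}\cD^{1/2}$. For a non-zero term $N_iN_{i'}\gtrsim N_{\min}N_{\max}$. Thus Lemma \ref{LP} (4) gives, with constants independent of $\epsilon$,
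\[
|I_3|\lesssim\epsilon\cD\sum_{j,k,l}N_{\max}^{-7/8}\lesssim\epsilon\cD.
\]
We now fix $\epsilon$ so that $|I_3|\le\frac\nu8\cD$ and Proposition \ref{stress} holds.

In $I_4$, consider first the terms with $N_k,N_l\le8N_j^4$. There $\sum_{k,l}\tau_k\tau_l\lesssim N_j$, so these terms contribute at most $C\sum_jN_j^2\|f_j\|_1$. By \eqref{F2} with $a=1$, this is at most $\gamma\cD+CR^2$. In the other non-zero terms $k\sim l$, $N_k\ge N_j^4$, and $l>j$. By \eqref{zz} they contribute at most
\[
C\sum_jN_j\|f_j\|_2\big(N_j^{-1/4}\cW^{1/2}+N_j^{-1/2}\cZ\big)\le\gamma\cD+C(\cW+\cZ^2).
\]
We insert \eqref{WS}, choose $\gamma$ small, and integrate in time to obtain \eqref{LEI}.
\end{proof}

We can now prove the bound that is independent of the volume.

\begin{proposition}\label{uniform}
There is a constant $A$ such that for all $x_0\in\R^2$, $R\ge1$, $L\ge AR$, and $n$, with probability at least $1-Ae^{-R^2}$,
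\begin{equation}\label{unif}
\cN_T(x_0,R)+\sup_{t\le T}\Big(\int\rho_{x_0,R}|\phi*Q(U,U)|+\|z-X\|^2_{H^{1/6}(B(x_0,R))}\Big)\le AR^2.
\end{equation}
\end{proposition}
\begin{proof}
By translation we take $x_0=0$. We denote the given radius by $M^{1/2}$, and let $(x,R)$ range over $\Z^2\times\N$. For $K\ge R_0$, we call $(x,R)$ \emph{$K$-admissible} if $R\ge Km(x)$.

By Propositions \ref{noise} and \ref{energy}, we have $\cZ^2+\cM^*\lesssim R^2$ simultaneously for all $R_0$-admissible pairs with $R\le L$, outside an event of probability at most
\[
\sum_{x\in\Z^2}\sum_{R\ge m(x)}2e^{-4R^2}\lesssim e^{-4M}\sum_{x\in\Z^2}\langle x\rangle^{-4}\lesssim e^{-M}.
\]
We work outside this event. Let $y_K(t)$ be the supremum of $R^{-2}\cE^*_{x,R}(t)$ over all $K$-admissible pairs; it is finite by periodicity. Assume that
\begin{equation}\label{Krange}
R_0\le K\le K_1\triangleq\min(e^M,LM^{-1/2}).
\end{equation}
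If $(x,R)$ is $K$-admissible and $|x'-x|\le2^iR$, then
\[
m(x')^2\le m(x)^2+1+i+\log K+\log(R/K)\lesssim(1+i)R^2/K^2,
\]
because $\log K\le M\le R^2/K^2$. The pairs $(x,2^iR)$ are also $K$-admissible. Decomposing $\R^2$ into dyadic annuli around $x$, we find
\[
R^{-4}\sum_j\int\rho_{x,R}\,m^4e_j\lesssim K^{-4}\sum_{i\ge0}2^{-3i}(1+i)^2(2^iR)^2y_K\lesssim K^{-4}R^2y_K.
\]
We insert this into \eqref{LEI} when $R\le L$. When $R>L$, periodicity gives $R^{-2}\cE^*_{x,R}\lesssim L^{-2}\cE^*_{0,L}$, and $(0,L)$ is $K$-admissible. Hence $y_K(t)\lesssim1+\int_0^t(1+K^{-4}V^4)y_Kds$, and so
\begin{equation}\label{yK}
y_K(t)\le C\exp\Big(CK^{-4}\int_0^tV^4ds\Big).
\end{equation}

Conversely, $y_K$ controls $V$. We have $\Delta_jU=\tilde\Delta_j(f_j+G_j(\Delta_jU))$, where $\tilde\Delta_j$ is a smooth cutoff to frequencies $O(N_j)$. Given $x'\in\R^2$, take the nearest $x\in\Z^2$ and $R=\lceil Km(x)\rceil$. The Cauchy-Schwarz inequality gives $|\Delta_jU(x')|\lesssim N_j\cE_{x,R}^{1/2}+\tau_j$. Therefore
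\begin{equation}\label{VK}
V(t)\le CK(1+y_K(t))^{1/2}.
\end{equation}

At time $t$ we apply \eqref{yK} and \eqref{VK} with
\[
K=K(t)\triangleq\Big(R_0^4+\int_0^tV^4ds\Big)^{1/4}.
\]
As long as $K(t)\le K_1$, they give $\frac d{dt}K^4=V^4\le CK^4$, so that $K(t)\le K_*\triangleq R_0e^{CT}$. We may assume that $K_*<K_1$. Indeed, we take $A>K_*$, and then the assertion is vacuous if $e^M\le K_*$. By continuity $K(T)\le K_*$, and hence $y_{K_*}(T)\lesssim1$.

Now take $\rho=\rho_{0,R}$ with $R=\lceil K_*M^{1/2}\rceil\le L$. By \eqref{LEI} and \eqref{WS},
\[
\cE^*(T)+\int_0^T\cD\,dt+\cW(T)+\cS(T)+\cZ^2\lesssim M.
\]
This controls all the terms of \eqref{unif} on $B=B(0,M^{1/2})$, as follows. The norms of $v$ are covered by \eqref{basic}. As $\phi$ is smooth, $\|\phi*Q(U,U)\|_1\lesssim\sum_jN_j^{-1}\|\Delta_jQ(U,U)\|_1\lesssim\cS$. Ladyzhenskaya's inequality gives $\|Q(v,v)\|_{L^2_TL^2(B)}\lesssim M$. By \eqref{prod}, $Q(v,z)$ and $Q(z,v)$ are $O(M^{1/2})$ in $L^2_TH^{-1/2}(B)$. By \eqref{zz}, $\|\Delta_jQ(z,z)\|_2\lesssim N_j^{1/4}M^{1/2}$, so the same is true of $Q(z,z)$. Finally, $z-X=\sum_j(z_j-\Delta_j^2X)$, and by \eqref{zzbar}
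\[
\|z_j-\Delta_j^2X\|_2\lesssim\|z_j-\bar z_j\|_2+\|\nabla F_j(\Delta_jX)\|_2\lesssim N_j^{-3/16}M^{1/2}.
\]
This is summable against $N_j^{1/6}$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thmE}]
Let $L,n\to\infty$. By Section \ref{gauss}, $(W,X,Q(X,X))$ converges in law to the corresponding triple $(W,X,Q(X))$ on the plane, in
\[
C([0,T];H^{-2}_\loc)\times C([0,T];\cC^{-1/8}_\loc)\times L^2_TH^{-2}_\loc,
\]
and $Q(X)$ is the a.s. limit of $Q(\phi_i*X,\phi_i*X)$.

By Proposition \ref{uniform}, $w\triangleq U-X=v+(z-X)$ is bounded in probability in $L^\infty_TL^2_\loc\cap L^2_TH^{1/6}_\loc$. Likewise, $\partial_tw=\Lambda\Delta w-\cK Q(U,U)-\Gamma*\phi*Q(U,U)$ is bounded in probability in $L^2_TH^{-2}_\loc$. By the Aubin-Lions lemma, $w$ is tight in $L^2_TH^{1/7}_\loc\cap C([0,T];H^{-1}_\loc)$ for every $T$. Moreover $z$ lies in a fixed ball of $L^\infty(0,\infty;\cC^{-1/8})$, which is compact and metrizable for the convergence of distributions. By Skorokhod's theorem, we may assume that all these objects converge a.s. along a subsequence.

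Since $\frac17>\frac18$, \eqref{prod} shows that the approximate stresses converge in $L^1_TH^{-2}_\loc$ to
\[
Q(w,w)+Q(w,X)+Q(X,w)+Q(X).
\]
For the same reason, this is the a.s. limit of $Q(\phi_i*U,\phi_i*U)$ for the limit field $U=X+w$. This proves (1) in Definition \ref{def}. Part (2) follows from \eqref{unif}, lower semicontinuity of the norms, and Fatou's lemma. For (3), the only non-local term is $\Gamma*\phi*Q(U,U)$. Its tail is uniformly small, because with probability at least $1-Ae^{-r^2}$
\[
\sup_{t\le T}\int_{|y|>r}\langle y\rangle^{-3}|\phi*Q(U,U)|dy\lesssim r^{-3}\sup_{t\le T}\int\rho_{0,r}|\phi*Q(U,U)|\le A/r.
\]
Finally, the increments of $W$ are independent of the past of $(U,W)$, and this persists in the limit.
\end{proof}

\section{Proof of Theorem \ref{thmU}}\label{secU}
Let $U$ be a tempered solution, and let $\zeta$ be an $\cF_0$-measurable random variable with $|\zeta|\le1$. Our goal is to show that
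\begin{equation}\label{goal}
\E[\zeta\mid U]=\E[\zeta\mid U(0)].
\end{equation}
Passing to the law of $(U,W,z,\zeta)$, we may assume that $\Omega$ is a standard Borel space, so that regular conditional probabilities exist and are carried by the fibers. We discard the null sets in Definition \ref{def}. Constants may now depend on $A$.

We define the long-range force $\beta$ and the modified force $S$ by
\begin{equation}\label{S}
\beta\triangleq-\Gamma*\phi*Q(U),\qquad S(t)\triangleq W(t)+\int_0^t\beta\,ds=U(t)-U(0)-\int_0^t\big(\Lambda\Delta U-\cK Q(U)\big)ds.
\end{equation}
The field $\beta$ is divergence-free and smooth in space. We replace each of its components by $\limsup_{i\to\infty}i\int_{(t-1/i)_+}^t\beta\,ds$. This version is predictable, and essential bounds on $\beta$ over $(0,t)$ hold at time $t$ itself. The same is true for differences of $\beta$ between two sample points. Then
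\begin{equation}\label{Y0}
\sup_{t\le T}|\beta(t,x)|\le Y_0(x)\triangleq C\sum_{i\ge0}2^{-3i}\cN_T(x,2^i).
\end{equation}
As $\cN_T(x,R)$ increases with $R$, \eqref{tail} implies $\|\cN_T(x,R)\|_{L^q(\Omega)}\lesssim_qR^2$. Hence all moments of $Y_0(x)$ are bounded uniformly in $x$.

The letter $\ell$ will range over $\{1,2,4,\dots\}$. For $\ell\ge2$, let $R_\ell\triangleq(50\log\ell)^{1/2}$, and let $\Omega_{x,\ell}$ be the event that
\begin{equation}\label{good}
\cN_T(x+k,R_\ell)\le AR_\ell^2\quad\forall\,k\in\Z^2,\ |k|\le\ell,\qquad\cN_T(x,2^i\ell)\le A4^i\ell^2\quad\forall\,i\ge0.
\end{equation}
By \eqref{tail}, $\PP(\Omega_{x,\ell}^c)\lesssim\ell^{-48}$. The first step is deterministic. A tilde denotes evaluation at $\tilde\omega$.

\begin{proposition}\label{local}
There is $\ell_0$ with the following property. Let $\ell\ge\ell_0$ and $t\le T$. Suppose that $\omega,\tilde\omega\in\Omega_{x,\ell}$ satisfy $U(0)=\tilde U(0)$, and $S=\tilde S$ on $[0,t]\times B(x,\ell)$. Then
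\[
\|U-\tilde U\|_{L^\infty_tH^{1/4}(B(x,\ell/5))}\le e^{-\ell/10}\qquad\text{and}\qquad|\beta(t,x)-\tilde\beta(t,x)|\lesssim\ell^{-1}.
\]
\end{proposition}
\begin{proof}
We take $x=0$ and write $R=R_\ell$ and $\delta\triangleq U-\tilde U$. By \eqref{S},
\begin{equation}\label{delta}
\partial_s\delta-\Lambda\Delta\delta+\cK(Q(U)-Q(\tilde U))=0\quad\text{in }(0,t)\times B(0,\ell),\qquad\delta(0)=0.
\end{equation}
Let $\chi_k=\chi(\cdot-k)$, $k\in\Z^2$, be a smooth partition of unity with $\supp\chi\subset B(0,1)$. Let $\chi'_k=\chi'(\cdot-k)$, where $\chi'\in C_c^\infty(B(0,2))$ equals one on $B(0,1)$, and set $\mathbf v_k\triangleq(\chi'_kv,\chi'_k\tilde v)$.

\emph{Step 1: a linear equation.} For $|k|\le\ell-1$, \eqref{good} and \eqref{delta} show that $(\partial_s-\Lambda\Delta)(\chi_k\delta)$ has norm $O(R^2)$ in $L^2_tH^{-3/2}$. Hence
\begin{equation}\label{crude}
\|\chi_k\delta\|_{C([0,t];H^{-1/2})\cap L^2_tH^{1/2}}\lesssim R^2.
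\end{equation}
As $U,\tilde U\in L^2_tH^{-1/2}_\loc$, we can pass to the limit in Definition \ref{def} (1). We find that in $B(0,\ell-3)$
\[
Q(U)-Q(\tilde U)=\cA\delta,\qquad\text{where }\cA\eta\triangleq Q(\eta,U)+Q(\tilde U,\eta).
\]
For $\eta$ supported in $B(k,1)$, \eqref{prod} and \eqref{good} give
\begin{align}
\|\cA\eta\|_{H^{-1/2}}&\lesssim\|\mathbf v_k\|_{H^{3/4}}\|\eta\|_{H^{-1/4}}+\|\eta\|_{H^{1/4}},\label{P1}\\
\|\cA\eta\|_{H^{-1}}&\lesssim R\|\eta\|_{H^{1/4}}.\label{P2}
\end{align}

\emph{Step 2: a weight adapted to the dissipation.} Let $g_k\triangleq\|\mathbf v_k\|_{H^{3/4}}^{8/3}\lesssim R^{2/3}\|\mathbf v_k\|_{H^1}^2$. With a constant $C_0$ to be chosen, define
\[
\Theta(s,y)\triangleq\sum_{|k|\le\ell}e^{-\langle(y-k)/R\rangle}g_k(s),\qquad\Phi(s,y)\triangleq\langle y\rangle+C_0\int_0^s\Theta(s',y)ds'.
\]
Grouping the points $k$ into squares of side $R/4$ and using \eqref{good}, we get $\int_0^t\Theta\,ds\lesssim R^{8/3}$. Also $|\nabla^i\Theta|\lesssim\Theta/R$ for each $i\ge1$. Therefore
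\begin{equation}\label{Phi}
0\le\Phi-\langle y\rangle\lesssim R^{8/3},\qquad|\nabla^i\Phi|\lesssim R^{5/3}\quad(i\ge1).
\end{equation}
We write $\mathfrak a$ for any quantity of the form $\exp(CR^{5/3})$. The key point is that $\mathfrak a=\ell^{o(1)}$, because $\frac53<2$.

Let $\theta_k\triangleq\chi_ke^{-\Phi}$ and $\eta_k\triangleq\theta_k\delta$. For $|k|\le\ell/2$,
\begin{equation}\label{eta}
\partial_s\eta_k+C_0\Theta\eta_k-\Lambda\Delta\eta_k+\cK\cA\eta_k=r_k\triangleq-\Lambda[\Delta,\theta_k]\delta+[\cK,\theta_k]\cA\delta.
\end{equation}
Since $\cK$ has range one, we may replace $\delta$ in $r_k$ by $\sum_{|k'-k|\le3}\chi_{k'}\delta=\sum_{|k'-k|\le3}e^\Phi\eta_{k'}$. Since its symbol is Lipschitz, $[\cK,\theta_k]$ has norm at most $C\int\langle\xi\rangle^2|\hat\theta_k|d\xi\lesssim\|\theta_k\|_{C^4}$ on $H^{-1}$ and on $H^{-1/2}$. By \eqref{Phi}, $\|\theta_k\|_{C^4}\le\mathfrak ae^{-\Phi(s,k)}$ and $\|e^\Phi\eta_{k'}\|_{H^{1/4}}\le\mathfrak ae^{\Phi(s,k)}\|\eta_{k'}\|_{H^{1/4}}$. Together with \eqref{P2}, this gives
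\[
\|r_k\|_{H^{-1}}\le\mathfrak a\sum_{|k'-k|\le3}\|\eta_{k'}\|_{H^{1/4}}.
\]

We take the $H^{-1/2}$-inner product of \eqref{eta} with $\eta_k$, and write $y_k\triangleq\|\eta_k\|^2_{H^{-1/2}}$ and $d_k\triangleq\|\eta_k\|^2_{H^{1/2}}$. The diffusion contributes at least $\nu(d_k-y_k)$. As $\|\chi'_k(\Theta-\Theta(s,k))\|_{C^1}\lesssim\Theta(s,k)/R$, for large $\ell$ we have
\[
\langle\Theta\eta_k,\eta_k\rangle_{H^{-1/2}}\ge\tfrac12\Theta(s,k)y_k\ge\tfrac1{2e}g_ky_k.
\]
By \eqref{P1} and interpolation,
\[
|\langle\cK\cA\eta_k,\eta_k\rangle_{H^{-1/2}}|\le C\big((g_ky_k)^{3/8}d_k^{5/8}+y_k^{1/8}d_k^{7/8}\big)\le\tfrac\nu4d_k+C_1(g_k+1)y_k,
\]
with $C_1$ independent of $C_0$. The choice $C_0=2eC_1$ removes the term $g_ky_k$, and leaves
\[
\dot y_k+\nu d_k\le\mathfrak a\sum_{|k'-k|\le3}\|\eta_{k'}\|_{H^{1/4}}^2.
\]
We sum over $|k|\le\ell/2$. For $|k'|\le\ell/2$ we use $\|\eta_{k'}\|^2_{H^{1/4}}\le y_{k'}^{1/4}d_{k'}^{3/4}$ and Young's inequality. For each of the $O(\ell)$ other indices, \eqref{crude} and \eqref{Phi} give $\int_0^t\|\eta_{k'}\|^2_{H^{1/4}}ds\le\mathfrak ae^{-\ell}$. Gronwall's inequality now yields $\sup_sy_k+\int_0^td_kds\le\ell\exp(\mathfrak a-\ell)$. Removing the weight, we obtain for large $\ell$
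\begin{equation}\label{small}
\|\chi_k\delta\|_{L^\infty_tH^{-1/2}\cap L^2_tH^{1/2}}\le e^{-\ell/6}\qquad\text{for }|k|\le\ell/4.
\end{equation}

\emph{Step 3: improving the norm.} Let $|k|\le\ell/4-3$. Define $\cA_k$ like $\cA$, with $\mathbf v_k$ in place of $(v,\tilde v)$, so that it satisfies \eqref{P1} for every $\eta$. Then $\eta=\chi_k\delta$ solves on $\R^2$
\begin{equation}\label{lin}
\partial_s\eta-\Lambda\Delta\eta+\cK\cA_k\eta=r\triangleq-\Lambda[\Delta,\chi_k]\delta+[\cK,\chi_k]\cA\delta,\qquad\eta(0)=0.
\end{equation}
The norm in \eqref{small} controls that of $L^8_tH^{-1/4}$, and $\|\mathbf v_{k'}\|_{L^{8/3}_tH^{3/4}}\lesssim R$. Hence \eqref{P1} gives $\|r\|_{L^2_tH^{-1/2}}\lesssim Re^{-\ell/6}$.

For a time interval $I$, let $\mathcal Y_I\triangleq C(I;H^{1/4})\cap L^4(I;H^{3/4})$. The Duhamel operator maps $L^2(I;H^{-3/4})$ boundedly into $\mathcal Y_I$. It also maps $L^\infty(I;H^{-7/6})$ into $\mathcal Y_I$, with norm $O(|I|^{1/24})$. By \eqref{prod},
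\[
\|\mathbf v_k\otimes\eta\|_{H^{1/4}}\lesssim\|\mathbf v_k\|_{H^{1/2}}\|\eta\|_{H^{3/4}},\qquad\|(z,\tilde z)\otimes\eta\|_{H^{-1/6}}\lesssim\|\eta\|_{H^{1/4}}.
\]
Thus \eqref{lin} can be solved by contraction in $\mathcal Y_I$ whenever $|I|$ and $\|\mathbf v_k\|_{L^4(I;H^{1/2})}$ are small. As $\int_0^t\|\mathbf v_k\|^4_{H^{1/2}}ds\lesssim R^4$, we can cover $[0,t]$ by $O(R^4)$ such intervals. The resulting solution equals $\chi_k\delta$, because \eqref{P1} and Gronwall's inequality give uniqueness in $C([0,t];H^{-1/2})\cap L^2_tH^{1/2}$. Hence, for large $\ell$,
\[
\|\chi_k\delta\|_{L^\infty_tH^{1/4}}\le e^{CR^4}e^{-\ell/6}\le e^{-\ell/7}.
\]
This proves the first assertion. With \eqref{P2}, it also gives $|\phi*(Q(U)-Q(\tilde U))|\le e^{-\ell/10}$ a.e. on $(0,t)\times B(0,\ell/5)$. By the second condition in \eqref{good}, the complement of this ball contributes at most $C\sum_i(2^i\ell)^{-3}4^i\ell^2\lesssim\ell^{-1}$ to $(\beta-\tilde\beta)(\cdot,0)$.
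\end{proof}

For an open set $O\subset\R^2$, let $\cG^O_t$ be the $\sigma$-field generated by the whole of $U(0)$ and the restriction of $S$ to $[0,t]\times O$.

\begin{proposition}\label{quasi}
There is a measurable random field $Y\ge Y_0$ with $\sup_x\E Y(x)^2<\infty$ and the following property. For all $t\le T$, $x$, and $\ell$, there is a $\cG_t^{B(x,\ell)}$-measurable random variable $\beta^\ell(t,x)$ such that a.s.
\begin{equation}\label{approx}
|\beta(t,x)-\beta^\ell(t,x)|\lesssim\ell^{-1}+\ell^{-2}Y(x).
\end{equation}
Moreover, $U|_{[0,T]}$ is $\cG^{\R^2}_T$-measurable up to null sets.
\end{proposition}
\begin{proof}
For $\ell<\ell_0$ we set $\beta^\ell\triangleq0$. Otherwise, with $\cG=\cG_t^{B(x,\ell)}$ and $0/0\triangleq0$, we set
\[
\beta^\ell(t,x)\triangleq\frac{\E[\beta(t,x)1_{\Omega_{x,\ell}}\mid\cG]}{\PP(\Omega_{x,\ell}\mid\cG)}.
\]
For a.e. $\omega\in\Omega_{x,\ell}$, this is an average of $\tilde\beta(t,x)$ over points $\tilde\omega$ as in Proposition \ref{local}. Hence $|\beta-\beta^\ell|\lesssim\ell^{-1}$ a.s. on $\Omega_{x,\ell}$. Also $Y_0(x)\lesssim\ell^2$ on $\Omega_{x,\ell}$, so $|\beta^\ell|\lesssim\ell^2$ everywhere. Thus \eqref{approx} holds with
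\[
Y(x)\triangleq Y_0(x)+\sum_{\ell\ge\ell_0}\ell^2(Y_0(x)+\ell^2)1_{\Omega_{x,\ell}^c}.
\]
Its second moment is bounded because $\PP(\Omega^c_{x,\ell})\lesssim\ell^{-48}$.

By the Borel-Cantelli lemma, $\liminf_\ell\Omega_{0,\ell}$ has full measure. On this event, Proposition \ref{local} with $\ell\to\infty$ shows that $U(0)$ and $S|_{[0,T]}$ determine $U|_{[0,T]}$.
\end{proof}

We recall a special case of the filtering theorem of Fujisaki, Kallianpur, and Kunita.

\begin{lemma}[\cite{FKK72}; see also {\cite[Chapter 8]{LS01}}]\label{FKK}
For $i\le n$, let $S^i_t=W^i_t+\int_0^t\beta^i_sds$, where the $W^i$ are independent standard $(\cF_t)$-Brownian motions and the $\beta^i$ are progressively measurable with $\E\int_0^T|\beta^i|^2ds<\infty$. Let $\cG_t$ be generated by a fixed $\cF_0$-measurable random variable and by the $S^i$ up to time $t$. If $\zeta$ is bounded and $\cF_0$-measurable, then the martingale $\zeta_t=\E[\zeta\mid\cG_t]$ has a continuous version, with quadratic variation
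\[
\int_0^t\sum_{i\le n}\big|\E[(\zeta-\zeta_s)\beta^i_s\mid\cG_s]\big|^2ds.
\]
\end{lemma}

\begin{proposition}\label{info}
We have $\E[\zeta\mid\cG^{\R^2}_T]=\E[\zeta\mid U(0)]$.
\end{proposition}
\begin{proof}
For $r\ge2$, write $B_r\triangleq B(0,r)$, $\cG^r_t\triangleq\cG^{B_r}_t$, and
\[
\zeta^r_t\triangleq\E[\zeta\mid\cG^r_t],\qquad\zeta_0\triangleq\E[\zeta\mid U(0)],\qquad c^r(t,x)\triangleq\E[(\zeta-\zeta^r_t)\beta(t,x)\mid\cG^r_t].
\]

\emph{Step 1: filtering.} Let $g\in L^2(B_r)$ be divergence-free. Reflecting its stream functions by $x\mapsto r^2x/|x|^2$, we obtain a divergence-free extension to $\R^2$ of norm $\sqrt2\|g\|_{L^2(B_r)}$. Hence, by \eqref{cov},
\begin{equation}\label{CM}
|\langle g,\varphi\rangle|\le\sqrt2\|g\|_{L^2(B_r)}\|\Pi\varphi\|_{L^2}\lesssim\|g\|_{L^2(B_r)}\|\varphi\|_\sigma\qquad\forall\,\varphi\in C_c^\infty(B_r).
\end{equation}
In particular, $\langle S,\varphi\rangle=0$ if $\|\varphi\|_\sigma=0$. We apply the Gram-Schmidt procedure to a dense sequence in $C_c^\infty(B_r)$. This gives a $\|\cdot\|_\sigma$-orthonormal sequence $\varphi_i$ such that $U(0)$ and the processes $\langle S,\varphi_i\rangle$ generate $(\cG^r_t)$ up to null sets.

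Define $\zeta^{r,n}$ and $c^{r,n}$ like $\zeta^r$ and $c^r$, using only $U(0)$ and the first $n$ of these processes. The field $c^{r,n}$ is divergence-free. By Lemma \ref{FKK}, \eqref{CM}, and Bessel's inequality, the quadratic variation of $\zeta^{r,n}$ is at most $C\int_0^T\|c^{r,n}\|^2_{L^2(B_r)}dt$. By martingale convergence, $c^{r,n}\to c^r$ in $L^2(\Omega\times[0,T]\times B_r)$ as $n\to\infty$. The Burkholder-Davis-Gundy inequality therefore gives
\begin{equation}\label{BDG}
\E|\zeta^r_T-\zeta_0|^{1/2}\lesssim\E\Big[\Big(\int_0^T\|c^r(t)\|^2_{L^2(B_r)}dt\Big)^{1/4}\Big].
\end{equation}

\emph{Step 2: comparison with larger balls.} Let $x\in B_r$ and $d=d(x)\triangleq r-|x|$. With $\beta^{1/2}\triangleq0$, we have $\beta=\sum_\ell(\beta^\ell-\beta^{\ell/2})$ in $L^2(\Omega)$. By \eqref{Y0} and \eqref{approx}, the term of index $\ell$ is bounded by $C\ell^{-1}(1+Y(x)/\ell)$. If $\ell\le d$, it is $\cG^r_t$-measurable and does not contribute to $c^r$. In any case it is $\cG^{r+\ell}_t$-measurable, so in its contribution we may replace $\zeta$ by $\zeta^{r+\ell}_t$. Setting
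\[
\mathcal I_\ell(t)\triangleq\E[(\zeta^{r+\ell}_t-\zeta^r_t)^2\mid\cG^r_t],
\]
we obtain
\[
|c^r(t,x)|\lesssim\sum_{\ell>d}\ell^{-1}\mathcal I_\ell(t)^{1/2}\,\E[1+\ell^{-2}Y(x)^2\mid\cG^r_t]^{1/2}.
\]
We use the Cauchy-Schwarz inequality with $\sum_{\ell>d}(d/\ell)^{1/2}\lesssim1$, and integrate over $B_r$. This gives
\[
\|c^r(t)\|^2_{L^2(B_r)}\lesssim\E[\Xi\mid\cG^r_t]\;r\sum_\ell\frac{\mathcal I_\ell(t)}\ell,\qquad\Xi\triangleq\sup_\ell\frac1r\int_{\{0<d(x)<\ell\}}\frac{1+\ell^{-2}Y(x)^2}{(\ell\,d(x))^{1/2}}dx.
\]
We have $\int_{\{0<d<\ell\}}(\ell d)^{-1/2}dx\le4\pi r$. Bounding the supremum by a sum in the part that involves $Y$, we get $\E\Xi\lesssim1+\sum_\ell\ell^{-2}\lesssim1$. By Doob's weak-type inequality, $\E[\sup_t\E[\Xi\mid\cG^r_t]^{1/3}]\lesssim1$, uniformly in $r$.

Let $\cH(r)\triangleq\int_0^T\E(\zeta^r_t)^2dt$. This function is non-decreasing with values in $[0,T]$, and $\int_0^T\E\mathcal I_\ell\,dt=\cH(r+\ell)-\cH(r)$. Thus \eqref{BDG} and H\"older's inequality give
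\begin{equation}\label{hier}
\E|\zeta^r_T-\zeta_0|^{1/2}\lesssim J(r)^{1/4},\qquad J(r)\triangleq r\sum_\ell\frac{\cH(r+\ell)-\cH(r)}\ell.
\end{equation}

\emph{Step 3: choice of the radius.} For $s>2$, the mean of $1/\log r$ over $[\max(2,s-\ell),s]$ is at most its mean over $[2,s]$, which is $O(1/\log s)$. By Tonelli's theorem,
\[
\int_2^\infty\frac{J(r)}{r\log r}dr=\int_2^\infty\sum_\ell\frac1\ell\int_{\max(2,s-\ell)}^s\frac{dr}{\log r}\,d\cH(s)\lesssim\int_2^\infty\frac{\sum_\ell\min(1,s/\ell)}{\log s}\,d\cH(s)\lesssim T.
\]
Since $\int_2^\infty\frac{dr}{r\log r}=\infty$, we must have $\liminf_{r\to\infty}J(r)=0$. On the other hand, $\zeta^r_T\to\E[\zeta\mid\cG_T^{\R^2}]$ in $L^1$ as $r\to\infty$. The claim now follows from \eqref{hier}.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thmU}]
Propositions \ref{quasi} and \ref{info} give \eqref{goal}, because $T$ is arbitrary. That is, $U$ and $\cF_0$ are conditionally independent given $U(0)$. For $t_0>0$, the process $U(t_0+\cdot)$ is a tempered solution for the filtration $(\cF_{t_0+t})$. Applying \eqref{goal} to it gives the Markov property.

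Now take two tempered solutions whose initial values have the same law. Form the disjoint union of their probability spaces, each with weight $\frac12$. Let $\zeta=\pm1$ label the two parts, and include it in $\cF_0$. The result is again a tempered solution, and $\E[\zeta\mid U(0)]=0$. By \eqref{goal}, $\E[\zeta\mid U]=0$, which says that the two solutions have the same law. Finally, $W$ is a measurable function of $U$ by Definition \ref{def} (3).
\end{proof}

\section{Appendix}
\subsection{Proof of Lemma \ref{thin}}
Let $\mu\triangleq\lambda-1$. Take a radial $\tilde\psi$ that equals one on $\supp\psi$, is supported in $\{||\xi|-1|\le2\mu\}$, and satisfies $|\nabla^i\tilde\psi|\le C\mu^{-i}$ for $i\le2$. Set $\hat\kappa\triangleq(|\xi|^2-1)\tilde\psi$. Then $\|\hat\kappa\|_{L^2}\le C\mu^{3/2}$ and $\|\Delta\hat\kappa\|_{L^2}\le C\mu^{-1/2}$. Hence $\|\kappa\|_{L^1}\le C\|\kappa\|_{L^2}^{1/2}\||x|^2\kappa\|_{L^2}^{1/2}\le C\mu^{1/2}$.

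\subsection{Proof of Lemma \ref{LP}}
(1) Translation by $y$ has norm at most $(1+|y|)^3$ for $\|\cdot\|_q$. Hence the usual proofs by convolution with rescaled Schwartz functions \cite[Lemmas 2.1 and 2.4]{BCD11} apply to every operator except $T_0$. We have $T_0G=\tilde t*\Delta_0G$ with $|\tilde t(y)|\lesssim\langle y\rangle^{-3}$, so it suffices to check that $\rho*\langle\cdot\rangle^{-3}\lesssim\rho$. Take $x_0=0$. The bound is clear for $|x|\le R$. For $|x|\ge R$, the region $|y|\le|x|/2$ contributes $O(\rho(x))$ to $\int\rho(x-y)\langle y\rangle^{-3}dy$. Its complement contributes $O(|x|^{-3}R^2)=O(\rho(x))$.

(2) If $N_k>8N_l$, then $g_k\cdot g_l$ has spectrum in an annulus of size $N_k$. It is therefore the divergence of a field whose $\|\cdot\|_1$-norm is $O(N_k^{-1}\|g_k\|_2\|g_l\|_2)$. As $|\nabla\rho|\lesssim\rho$, the same bound holds for $\langle g_k,g_l\rangle_\rho$. Schur's test concludes the proof.

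(3) The kernel $t_j$ of $T_j$ satisfies $|t_j(y)|\lesssim|y|^{-3}$. By Mikhlin's theorem, convolution with $y\,t_j(y)$ is bounded on $L^{3/2}$. Both bounds are uniform in $j$. Tile $\R^2$ by squares $P$ of side $R$, let $\rho_P\triangleq\sup_P\rho$, and let $Rd$ be the distance between the centers of $P$ and $P'$. We claim that $1_Pg$ and $1_{P'}G$ contribute at most
\[
CR^{-1}(\rho_P+\rho_{P'})\langle d\rangle^{-3}\|g\|_{L^3(P)}\|G\|_{L^{3/2}(P')}.
\]
For $d\ge2$, this follows from the kernel bound and H\"older's inequality. For $d<2$, we expand $\rho(x)-\rho(y)=\nabla\rho(x)\cdot(x-y)+O(\rho_PR^{-2}|x-y|^2)$. We apply Mikhlin's theorem to the first term and Young's convolution inequality to the second. To sum over the squares, we normalize $\|g\|_3=\|G\|_{3/2}=1$, and use $ab\le a^3+b^{3/2}$ together with $\sum_{P'}\rho_{P'}\langle d\rangle^{-3}\lesssim\rho_P$.

(4) The vanishing follows from the supports. The bound with $N_j$ follows from (1), and this settles the case $j=0$. For $j\ge1$, the bound with $N_k$ follows from $T_jQ(a_k,a'_l)=\Pi\Delta_j(a'_l\cdot\nabla a_k)$. The bound with $N_l$ is needed only when $l\le j$. If $\pi_j$ is the kernel of $\Pi\Delta_j$, then in that case
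\[
\cR_j(a_k,a_l')^\pm(x)=\int\Big(\big(a_l'^{\mp}(x-y)-a_l'^{\mp}(x)\big)\cdot\nabla\pi_j(y)\Big)a_k^\pm(x-y)\,dy.
\]
We conclude by the mean value theorem and the bound $\int|y|(1+|y|)^3|\nabla\pi_j|dy\lesssim1$.

\subsection{Proof of Proposition \ref{noise} and convergence of the Gaussian objects}\label{gauss}
Write $X^\pm=X_u\pm X_b$, where $X_u$ and $X_b$ are independent, and $X_k\triangleq\Delta_k^2X$. The Fourier modes of $X_u$ and $X_b$ are Ornstein-Uhlenbeck processes. Up to time $T$, the mode $\xi\in\frac{2\pi}L\Z^2$ contributes $O(L^{-2}\langle\xi\rangle^{2\alpha-2})$ to the variance at a point. For an increment between times $s$ and $t$, there is an extra factor $\min(1,\langle\xi\rangle^2|t-s|)$.

The matrix $\E[X_k^\pm\otimes X_l^\mp]$ is invariant under the symmetries of the square, and hence scalar. Thus $\E Q(X_k,X_l)=0$. For $k\sim l$, Wick's theorem gives
\[
\E|\Delta_jQ(X_k,X_l)(t,x)|^2\lesssim N_k^{4\alpha-4}L^{-4}\#\{(\xi,\xi'):|\xi|,|\xi'|\lesssim N_k,\ |\xi+\xi'|\le2N_j\}\lesssim N_k^{4\alpha}\min\Big(1,\frac{N_j}{N_k}\Big)^2.
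\]
For time increments there is an extra factor $\min(1,N_k^2|t-s|)$. Let $[g]_q\triangleq\sup_x\|\sup_{t\le T}|g(t,x)|\|_{L^q(\Omega)}$. By Gaussian hypercontractivity and Kolmogorov's criterion, for all $q<\infty$,
\[
[\Delta_kX]_q\lesssim N_k^{\alpha'},\qquad[\Delta_jQ(X_k,X_l)]_q\lesssim N_k^{2\alpha'}\min(1,N_j/N_k).
\]
As $|\nabla F_k(y)|\le\tau_k^{2-p}|y|^{p-1}$ for $k\ge1$, the choice of $p$ gives $[\nabla F_k(\Delta_kX)]_q+[\bar z_k-X_k]_q\lesssim N_k^{-3}$. We bound the suprema over indices in $\cZ$ by sums, and use $\E\sup_t\|g\|_2\lesssim R[g]_2$. Because $2\alpha'<\frac14$,
\[
\E\cZ\lesssim R\Big(1+\sum_{j,k}N_j^{-1/2}N_k^{1/4}\big(N_k^{2\alpha'}\min(1,N_j/N_k)+N_k^{-2}\big)\Big)\lesssim R.
\]

Now shift $(\xi_u,\xi_b)$ by an element of norm $a$ in $L^2([0,T]\times\mathbb T_L)$. Then $\Delta_kX$ changes by $O(aN_k^{\alpha-1})$ in $L^\infty_TL^2(\mathbb T_L)$, and hence also in $\|\cdot\|_2$, as $R\le L$. By Lemma \ref{F} and \eqref{basic}, $\cZ$ changes by at most $Ca\sup_k(N_k^{1/2}+N_k^{3/8})N_k^{\alpha-1}\lesssim a$. The Gaussian concentration inequality \cite[Section 4.5]{B98} gives $\PP(\cZ>\E\cZ+s)\le e^{-cs^2}$, which proves Proposition \ref{noise}.

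Finally, we justify the convergence used at the end of Section \ref{secE}. As $L,n\to\infty$, the covariances of $(W,X)$ against test functions are Riemann sums that converge to the covariances on the plane. The bounds above and Kolmogorov's criterion give tightness, because $\alpha'<\frac18$. The same Wick computation gives, for $\chi\in C_c^\infty$,
\[
\E\big\|\chi\big(Q(\phi_{i+1}*X,\phi_{i+1}*X)-Q(\phi_i*X,\phi_i*X)\big)\big\|^2_{L^2_TH^{-2}}\lesssim_\chi2^{-i/2},
\]
uniformly in $L$ and $n$, and also on the plane. Indeed, the difference of the mollifiers costs a factor $2^{-i/2}(\langle\xi\rangle+\langle\xi'\rangle)^{1/2}$, and
\[
\iint\langle\xi+\xi'\rangle^{-4}(\langle\xi\rangle+\langle\xi'\rangle)^{1/2}\langle\xi\rangle^{2\alpha-2}\langle\xi'\rangle^{2\alpha-2}d\xi\,d\xi'<\infty.
\]
Hence $Q(X)$ exists on the plane as an a.s. limit, and $Q(X,X)$ converges to it in law jointly with $(W,X)$.

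\end{document}
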